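\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand\CC{\mathbb{C}}
\newcommand\RR{\mathbb{R}}
\newcommand\EE{\mathbb{E}}
\newcommand\PP{\mathbb{P}}
\newcommand\cG{\mathcal{G}}
\newcommand\cK{\mathcal{K}}
\newcommand\lmin{\lambda_{\min}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\title[Block modifications and the separability threshold]{On block-modified random matrices and the exact\\ separability threshold for qubit--qudit states}
\author{Claude}
\date{Autonomous unpublished manuscript}

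\begin{document}

\begin{abstract}
We determine the separability threshold for random qubit--qudit states. For large $d$, a random state on $\CC^2\otimes\CC^d$ induced by an environment of dimension $s\sim 2cd$ is entangled if $c<2+\sqrt3$ and separable if $c>2+\sqrt3$. This is also the threshold of the partial transposition, so there is no interval of values of $c$ in which PPT entanglement is typical. The proof uses a sufficient condition for separability in terms of a circle of block modifications. We also show that, for blocks of any fixed size $n$, no positive map has a better threshold than the transposition, even if it is chosen after seeing the state, provided that its output dimension is a small multiple of $d$. For maps chosen in advance, the transposition remains optimal when both dimensions grow.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper builds on the work of Arizmendi, Nechita and Vargas \cite{ANV} on random matrices whose blocks are transformed by a linear map. Given a self-adjoint, unitarily invariant random matrix $X\in M_n(\CC)\otimes M_d(\CC)$ and a linear map $\varphi:M_n(\CC)\to M_k(\CC)$, they described the limit, as $d\to\infty$, of the eigenvalue distribution of
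$$X^\varphi:=[\varphi\otimes\mathrm{id}_d](X).$$
Our aim is to compare all the maps $\varphi$ with each other, and to decide in this way when $X$ is separable. The main example is the Wishart matrix $W=\frac1{nd}GG^*$, where $G$ is an $nd\times s$ standard complex Gaussian matrix and $s\sim cnd$. Up to normalization, $W$ is the random state induced by an environment of dimension $s$.

Block modifications are studied because a state is separable exactly when every positive map leaves it positive \cite{HHH}. Each positive map detects the entanglement of $W$ up to some threshold value of $c$. For the transposition, that is, for the PPT criterion, the threshold is $4$ when $n=d$, by Aubrun \cite{Au}, and
\begin{equation}\label{eq:cn}
c_n=2+2\sqrt{1-1/n^2}
\end{equation}
when $n$ is fixed, by Banica and Nechita \cite{BN1}. Other maps were treated in \cite{BN2,JLN,ANV}, and general limitations of positive maps were found in \cite{AS,LLCM}. Much less is known about separability itself. Aubrun, Szarek and Ye \cite{ASY} found the order of its threshold up to logarithmic factors. For fixed $n$, Collins, Hayden and Nechita \cite{CHN} and Nechita \cite{Ne} gave necessary conditions and sufficient conditions. These show that PPT entangled states are typical for some parameters once $n$ is large: $n>16$ suffices for shifted GUE matrices, and \cite[Theorem 1.1]{Ne} covers Wishart matrices with $n\geq25$. For $n=2$, PPT entangled states exist as soon as $d\geq4$ \cite{Ho}. Here the explicit bound of \cite{Ne} gives separability for $c>41.3$, and the results of \cite{CNY,Jo} on separability from the spectrum give it for $c>(2+\sqrt3)^2\approx13.9$. To our knowledge the exact threshold was not known for any fixed $n\geq2$, and neither was the best threshold that a positive map can reach.

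We answer the first question for $n=2$: \emph{the separability threshold of random qubit--qudit states is}
$$c_2=2+\sqrt3\approx3.73$$
(Theorem \ref{thm:main}). We answer the second for every $n$: \emph{the transposition is the best positive map}. For $c>c_n$, with high probability, $W^\varphi\geq0$ holds simultaneously for all positive maps of output dimension at most $\delta d$, where $\delta=\delta(n,c)>0$ (Theorem \ref{thm:adaptive}). When both $n$ and $d$ grow, no positive map chosen in advance, of output dimension subexponential in $\min(n,d)$, has a threshold above $4$, provided that $n\gg\log d$ (Theorem \ref{thm:balanced}).

For $n=2$, the key step is to express a sufficient condition for separability through block modifications. If $A,B,H,K$ are self-adjoint, we show that
$$\begin{pmatrix}A&H+zK\\H+\bar zK&B\end{pmatrix}\geq0\ \text{ for all }|z|=1
\quad\Longrightarrow\quad
\begin{pmatrix}A&H+iK\\H-iK&B\end{pmatrix}\text{ is separable.}$$
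The values $z=\pm i$ give the PPT condition. The other values correspond to maps which are not positive. However, their Choi matrices obey the same spectral bounds and the same second moment bound as those of positive maps. A computation in the free limit shows that, among all maps with these properties, the transposition pushes the spectrum of $W$ furthest to the left.

Section \ref{sec:prelim} collects the facts we need on random matrices and their free limits. The separability criterion is proved in Section \ref{sec:criterion}, and the comparison of block modifications in Section \ref{sec:edge}. The two are combined in Section \ref{sec:threshold}. Section \ref{sec:maps} deals with positive maps on blocks of any size, and Section \ref{sec:examples} with examples.

\section{Block modifications and free probability}\label{sec:prelim}

\subsection{Basic definitions}

We write $M_n=M_n(\CC)$, with matrix units $E_{ij}$. The operator norm is $\|\cdot\|$ and the Hilbert--Schmidt norm is $\|\cdot\|_2$. A matrix $X=\sum E_{ij}\otimes X_{ij}\in M_n\otimes M_d$ is \emph{separable} if it is a sum of tensor products of positive semidefinite matrices. Separable matrices form a closed convex cone. By \cite{HHH}, $X$ is separable if and only if $X^\varphi\geq0$ for all positive maps $\varphi:M_n\to M_d$. We write $X^\Gamma$ when $\varphi$ is the transposition, and call $X$ \emph{PPT} if $X\geq0$ and $X^\Gamma\geq0$.

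All maps $\varphi:M_n\to M_k$ below are linear and preserve adjoints. The Choi matrix of $\varphi$ is
$$C=C_\varphi=\sum_{i,j}\varphi(E_{ij})\otimes E_{ij}\in M_k\otimes M_n,$$
and $\Tr_n$ denotes the partial trace over the factor $M_n$. If $(\sigma_a)_{a\leq n^2}$ is an orthonormal basis of $M_n$ made of self-adjoint matrices, then
\begin{equation}\label{eq:moments}
\Tr_nC=\varphi(I),\qquad \Tr_nC^2=\sum_{i,j}\varphi(E_{ij})\varphi(E_{ji})=\sum_a\varphi(\sigma_a)^2.
\end{equation}
We shall also use the crude bounds
\begin{equation}\label{eq:crude}
\|X^\varphi\|\leq\sum_{i,j}\|\varphi(E_{ij})\|\,\|X_{ij}\|\leq n^2\|C_\varphi\|\,\|X\|.
\end{equation}
A non-zero positive map $\varphi$ takes values supported on the range of $\varphi(I)$. It can thus be written as $\varphi(I)^{1/2}\varphi_0(\cdot)\varphi(I)^{1/2}$, with $\varphi_0$ unital and positive on that range. To prove that $X^\varphi\geq0$, we may therefore always take $\varphi$ unital.

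\subsection{Unitarily invariant matrices and their limits}

Let $\mu$ be a compactly supported probability measure on $\RR$, with free cumulants $\kappa_p(\mu)$ and $R$-transform $R_\mu(z)=\sum_{p\geq0}\kappa_{p+1}(\mu)z^p$. Put $\lmin(\mu)=\min\supp\mu$. Let $\mathcal A$ be a $C^*$-algebra with a faithful tracial state, and let $x=(x_{ij})\in M_n(\mathcal A)$ have distribution $\mu$ and be free from $M_n$. By \cite[Lecture 14]{NS},
\begin{equation}\label{eq:rcyclic}
\kappa_p(x_{i_1j_1},\dots,x_{i_pj_p})=n^{1-p}\kappa_p(\mu)\Tr(E_{i_1j_1}\cdots E_{i_pj_p}).
\end{equation}
We denote by $\mu^\varphi$ the distribution of $x^\varphi=\sum\varphi(E_{ij})\otimes x_{ij}$. For the transposition, \cite[Theorem 5.1]{ANV} gives
\begin{equation}\label{eq:RGamma}
R_{\mu^\Gamma}(z)=\frac{n+1}2R_\mu(z/n)-\frac{n-1}2R_\mu(-z/n).
\end{equation}

Let $n$ be fixed and let $X_d\in M_n\otimes M_d$ be self-adjoint and unitarily invariant. We say that $X_d$ \emph{converges strongly} to $\mu$ if, almost surely, its eigenvalue distribution tends to $\mu$ and its spectrum tends to $\supp\mu$ in the Hausdorff distance. In that case, by the theorem of Collins and Male \cite{CM}, $X_d^\varphi$ converges strongly to $\mu^\varphi$ for each fixed $\varphi$. In particular,
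\begin{equation}\label{eq:strong}
\lmin(X_d^\varphi)\longrightarrow\lmin(\mu^\varphi)\qquad\text{almost surely.}
\end{equation}

The measure $\mu$ is \emph{freely infinitely divisible with parameters $(m,\nu)$} if
\begin{equation}\label{eq:fid}
R_\mu(z)=m+\int\frac{z}{1-tz}\,d\nu(t),
\end{equation}
where $m\in\RR$ and $\nu$ is a finite positive measure with compact support. We always take $\nu\neq0$. The semicircle law of mean $m$ and variance $\sigma^2$ has $\nu=\sigma^2\delta_0$. The free Poisson law $\pi_c$ has $m=c$ and $\nu=c\delta_1$.

\subsection{Wishart matrices}

Throughout, $G$ is an $nd\times s$ matrix of independent standard complex Gaussian variables, and $W=\frac1{nd}GG^*\in M_n\otimes M_d$ is the Wishart matrix of parameters $(d,s)$. If $n$ is fixed and $s/(nd)\to c>0$, then $W$ converges strongly to $\pi_c$.

We use two standard Gaussian estimates. First, if two sets of matrices are at Hilbert--Schmidt distance at least $r$, and $G$ lies in the first with probability at least $1/2$, then it lies in the second with probability at most $e^{-r^2}$. Second, a standard complex Gaussian matrix $Y$ of size $d_1\times d_2$ satisfies
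\begin{equation}\label{eq:norm}
\PP\big(\|Y\|>\sqrt2(\sqrt{d_1}+\sqrt{d_2})+r\big)\leq e^{-r^2}.
\end{equation}
Hence, for $s\geq nd$, the event $\cG=\{\|G\|\leq4\sqrt s\}$ has probability at least $1-e^{-s}$.

We need a version of \eqref{eq:strong} which is uniform in $\varphi$. It follows from a theorem of Chen, Garza-Vargas and van Handel \cite[Theorem 1.1]{CGV}. Let $P$ be a non-commutative polynomial of degree $2$ with coefficients in $M_D$, let $\mathbf S$ be an $r$-tuple of independent normalized GUE matrices of size $N$, and let $\mathbf s$ be a free semicircular $r$-tuple. Their theorem provides $\gamma_r>0$ such that, for $\varepsilon\in(0,1]$ and $D\leq e^{\gamma_rN\varepsilon^2}$,
\begin{equation}\label{eq:CGV}
\PP\big(\|P(\mathbf S)\|\geq(1+\varepsilon)\|P(\mathbf s)\|\big)\leq\frac N{\gamma_r\varepsilon}e^{-\gamma_rN\varepsilon^2}.
\end{equation}

\begin{proposition}\label{prop:uniform}
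Fix positive integers $n,p,q$ and $\varepsilon>0$. Put $c=p/(nq)$ and $(d,s)=(qN,pN)$. There is $\gamma>0$ such that, for all large $N$, all $k\leq e^{\gamma d}$ and all unital $\varphi:M_n\to M_k$ with $\|C_\varphi\|\leq n$,
$$\PP\big(\lmin(W^\varphi)\leq\lmin(\pi_c^\varphi)-\varepsilon\big)\leq e^{-\gamma d}.$$
\end{proposition}
\begin{proof}
We may assume $\varepsilon\leq1$. The matrix $G/\sqrt N$ is an $nq\times p$ array of blocks $(S+iS')/\sqrt2$, where all the $S,S'$ are independent normalized GUE matrices of size $N$. Thus $W^\varphi=P(\mathbf S)$ for a polynomial $P$ of degree $2$ in $2npq$ variables, with coefficients in $M_{kq}$. Letting $N\to\infty$ with $\varphi$ fixed shows that $P(\mathbf s)$ has distribution $\pi_c^\varphi$, so its spectrum is $\supp\pi_c^\varphi$. Put $M=1+n^3(1+\sqrt c)^2$. By \eqref{eq:crude},
$$\|M-P(\mathbf s)\|=M-\lmin(\pi_c^\varphi)\in[1,2M].$$
Now apply \eqref{eq:CGV} to $M-P$, with $\varepsilon/(2M)$ in place of $\varepsilon$.
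\end{proof}

The next lemma removes the arithmetic restriction on $(d,s)$.

\begin{lemma}\label{lem:reduction}
Let $\cK_d\subset M_n\otimes M_d$ be closed convex cones such that, for $d\leq d'$, compression to $\CC^n\otimes\CC^d$ maps $\cK_{d'}$ into $\cK_d$. Suppose that $\PP(W\notin\cK_d)\leq e^{-\gamma d}$ whenever $(d,s)=(qN,pN)$ and $N\geq N_0$. If $c>p/(nq)$, then
$$\PP(W\notin\cK_d)\leq e^{-\gamma d/2}\qquad\text{for all }d\geq d_0\text{ and all }s\geq cnd,$$
where $d_0$ depends only on $n,c,p,q,\gamma,N_0$.
\end{lemma}
\begin{proof}
Put $N=\lfloor s/p\rfloor$. For large $d$ we have $qN\geq(cnq/p)d-q\geq d$ and $N\geq N_0$. Let $J$ run over the $s$ cyclic shifts of $\{1,\dots,pN\}$ in $\{1,\dots,s\}$, and let $G_J$ be the submatrix of $G$ with columns in $J$. Then $W$ is a positive multiple of $\sum_JG_JG_J^*$. Up to a scalar, each term is distributed as a compression of the Wishart matrix of parameters $(qN,pN)$. Hence $\PP(W\notin\cK_d)\leq p(N+1)e^{-\gamma qN}\leq e^{-\gamma d/2}$ for large $d$.
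\end{proof}

\section{A separability criterion}\label{sec:criterion}

In this section $n=2$ and nothing is random. We write a self-adjoint matrix $X\in M_2\otimes M_d$ as
$$X=\begin{pmatrix}A&H+iK\\H-iK&B\end{pmatrix},\qquad\text{and put}\qquad X(z)=\begin{pmatrix}A&H+zK\\H+\bar zK&B\end{pmatrix}\quad(|z|=1),$$
where $A,B,H,K$ are self-adjoint. Then $X(z)=X^{\varphi_z}$, where $\varphi_z:M_2\to M_2$ fixes $E_{11}$ and $E_{22}$, and
\begin{equation}\label{eq:phiz}
\varphi_z(E_{12})=\alpha E_{12}+\bar\beta E_{21},\qquad\alpha=\frac{1-iz}2,\quad\beta=\frac{1+iz}2.
\end{equation}

The following lemma is due to Kraus, Cirac, Karnas and Lewenstein \cite{KCKL}, who also derived sufficient conditions for separability from it. We include a short proof.

\begin{lemma}\label{lem:real}
If $X\geq0$ and either $K=0$ or $H=0$, then $X$ is separable.
\end{lemma}
\begin{proof}
The two cases are conjugate under $\mathrm{diag}(1,i)\otimes I$, so let $K=0$. Since the separable cone is closed, we may assume that $A$ is invertible. With the spectral decomposition $A^{-1/2}HA^{-1/2}=\sum_jt_jP_j$, we have
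$$X=\sum_j\begin{pmatrix}1&t_j\\t_j&t_j^2\end{pmatrix}\otimes A^{1/2}P_jA^{1/2}+E_{22}\otimes(B-HA^{-1}H).$$
The Schur complement $B-HA^{-1}H$ is positive semidefinite because $X$ is.
\end{proof}

We now split $X$ into one matrix of each kind. The construction adapts the variational argument of Ando \cite{An} for operators of numerical radius one.

\begin{theorem}\label{thm:criterion}
If $X(z)\geq0$ for all $|z|=1$, then $X$ is separable.
\end{theorem}
\begin{proof}
For finitely supported sequences $u=(u_j)_{j\geq0}$ and $v=(v_j)_{j\geq0}$ in $\CC^d$, put
$$Q(u,v)=\sum_{j\geq0}\Big[\langle u_j,Au_j\rangle+2\re\langle u_j,Hv_j\rangle+\langle v_j,Bv_j\rangle+2\re\langle u_{j+1},Kv_j\rangle\Big].$$
This is the average over the unit circle of $\langle\xi(z),X(z)\xi(z)\rangle$, where $\xi(z)=(\sum u_jz^j,\sum v_jz^j)$. Hence $Q\geq0$. The quotient of a Hilbertian seminorm by a subspace is again a Hilbertian seminorm. So there are positive semidefinite matrices $P,R\in M_d$ such that
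$$\langle a,Pa\rangle=\inf\{Q(u,v):u_0=a\},\qquad\langle b,Rb\rangle=\inf\{Q(u,v):u_0=0,\ v_0=b\}.$$

Fix $a,b\in\CC^d$. If $u_0=a$ and $v_0=b$, the terms of $Q$ containing $u_0$ add up to $\langle a,Aa\rangle+2\re\langle a,Hb\rangle$, and the infimum of the remaining terms is $\langle b,Rb\rangle$. Therefore
$$\langle a,Pa\rangle\leq\langle a,Aa\rangle+2\re\langle a,Hb\rangle+\langle b,Rb\rangle.$$
If instead $u_0=0$, $v_0=b$ and $u_1=a$, the summand $j=0$ equals $\langle b,Bb\rangle+2\re\langle a,Kb\rangle$. The other summands give the value of $Q$ on the shifted sequences, whose infimum is $\langle a,Pa\rangle$. Therefore
$$\langle b,Rb\rangle\leq\langle b,Bb\rangle+2\re\langle a,Kb\rangle+\langle a,Pa\rangle.$$
Replace $b$ by $ib$ in the second inequality. The two inequalities then say that both terms in
$$X=\begin{pmatrix}A-P&H\\H&R\end{pmatrix}+\begin{pmatrix}P&iK\\-iK&B-R\end{pmatrix}$$
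are positive semidefinite. Both are separable by Lemma \ref{lem:real}.
\end{proof}

\section{Lower edge of the modified distribution}\label{sec:edge}

We first isolate the properties that the maps $\varphi_z$ share with positive maps.

\begin{definition}
A map $\varphi:M_n\to M_k$ is \emph{admissible} if its Choi matrix satisfies
$$\Tr_nC=I,\qquad\Tr_nC^2\leq nI,\qquad-I\leq C\leq nI.$$
\end{definition}

\begin{lemma}\label{lem:admissible}
Unital positive maps are admissible. So are the maps $\varphi_z$, $|z|=1$.
\end{lemma}
\begin{proof}
Let $\varphi$ be unital and positive. Kadison's inequality $\varphi(\sigma)^2\leq\varphi(\sigma^2)$, valid for self-adjoint $\sigma$, and \eqref{eq:moments} give $\Tr_nC^2\leq\varphi(\sum_a\sigma_a^2)=nI$. Let $\Pi$ be the projection on a uniformly random line of $\CC^n$. We have $\EE\Pi=I/n$ and $n(n+1)\EE[\Pi\otimes\bar\Pi]=I+\sum E_{ij}\otimes E_{ij}$. Hence
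$$I+C=n(n+1)\EE[\varphi(\Pi)\otimes\bar\Pi]\geq0,\qquad nI-C=n(n+1)\EE[\varphi(\Pi)\otimes(I-\bar\Pi)]\geq0.$$

In \eqref{eq:phiz} we have $|\alpha|^2+|\beta|^2=1$. The Choi matrix of $\varphi_z$ is the direct sum of $\left(\begin{smallmatrix}1&\alpha\\\bar\alpha&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}0&\beta\\\bar\beta&0\end{smallmatrix}\right)$, so its eigenvalues $1\pm|\alpha|$ and $\pm|\beta|$ lie in $[-1,2]$. By \eqref{eq:moments}, $\Tr_2C=I$ and $\Tr_2C^2=(1+|\alpha|^2+|\beta|^2)I=2I$.
\end{proof}

The next bound comes from Lehner's method of completing a square on the Fock space \cite{Le}. Related formulas for Wishart-type operators appear in \cite{PvH,MS}.

\begin{proposition}\label{prop:lehner}
Let $\mu$ be freely infinitely divisible with parameters $(m,\nu)$, and let $\varphi:M_n\to M_k$ be unital. If $v>0$ and $v+tC$ is positive definite for all $t\in\supp\nu$, then
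$$\lmin(\mu^\varphi)\geq m-\frac vn-\Big\|\int\Tr_n\big[C^2(v+tC)^{-1}\big]\,d\nu(t)\Big\|.$$
\end{proposition}
\begin{proof}
Let $\mathcal F$ be the full Fock space over $\mathcal H=M_n\otimes L^2(\nu)$, where $M_n$ carries the Hilbert--Schmidt product. Let $\ell(f)$ be the creation operators. Let $\Lambda(T)$ be the gauge operators, which kill the vacuum and apply $T$ to the first tensor factor. In the vacuum state, the only free cumulants of creation, annihilation and gauge operators which can be non-zero are
$$\kappa_{r+2}\big(\ell(f)^*,\Lambda(T_1),\dots,\Lambda(T_r),\ell(g)\big)=\langle f,T_1\cdots T_rg\rangle;$$
see \cite[Lecture 13]{NS}. Define
$$y_{ij}=m\delta_{ij}+n^{-1/2}\big(\ell(E_{ij}\otimes1)+\ell(E_{ji}\otimes1)^*\big)+n^{-1}\Lambda(E_{ij}\otimes t),$$
where $E_{ij}\otimes t$ acts on $\mathcal H$ by left multiplication. Since $\kappa_{r+2}(\mu)=\int t^rd\nu$, the $y_{ij}$ have the cumulants \eqref{eq:rcyclic}. So $y^\varphi=\sum\varphi(E_{ij})\otimes y_{ij}$ has distribution $\mu^\varphi$, and its spectrum contains $\supp\mu^\varphi$.

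Put $V=\sum\varphi(E_{ij})\otimes\ell(E_{ij}\otimes1)$ and $\Delta=v+\sum\varphi(E_{ij})\otimes\Lambda(E_{ij}\otimes t)$. Identify $M_n$ with $\CC^n\otimes\CC^n$ through $E_{ij}=e_i\otimes e_j$. The operator $\Delta$ acts as $v$ on the vacuum component, and as $v+tC$ on its complement $\CC^k\otimes\mathcal H\otimes\mathcal F$. Thus $\Delta$ is positive and invertible. Moreover $V(\xi\otimes\eta)=\sum_jC(\xi\otimes e_j)\otimes e_j\otimes1\otimes\eta$, so
$$V^*\Delta^{-1}V=\int\Tr_n\big[C^2(v+tC)^{-1}\big]\,d\nu(t)\otimes I_{\mathcal F}.$$
With $Y=\Delta^{1/2}+\sqrt n\,\Delta^{-1/2}V$, the claim follows from
\[ny^\varphi=nm-v+\Delta+\sqrt n\,(V+V^*)=nm-v+Y^*Y-nV^*\Delta^{-1}V.\qedhere\]
\end{proof}

In the scalar case the bound is sharp. This is well known; here is a proof.

\begin{lemma}\label{lem:edge}
Let $\mu$ have parameters $(m,\nu)$, and put $T=\max(0,-\min\supp\nu)$. Then
$$\lmin(\mu)=\sup_{u>T}F(u),\qquad\text{where}\quad F(u)=m-u-\int\frac{d\nu(t)}{u+t}.$$
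\end{lemma}
\begin{proof}
Proposition \ref{prop:lehner} with $n=k=1$ gives $\lmin(\mu)\geq\sup F$. For $\lambda<\lmin(\mu)$, let $U(\lambda)=\big(\int(y-\lambda)^{-1}d\mu(y)\big)^{-1}$. This function is positive and analytic, has negative derivative, and tends to $+\infty$ at $-\infty$. Since $F(u)=R_\mu(-1/u)-u$, the relation between the Cauchy transform and the $R$-transform gives $F(U(\lambda))=\lambda$ near $-\infty$. By analyticity, this persists as long as $U(\lambda)>T$.

Suppose that $U(\lambda_0)=T$ for some $\lambda_0<\lmin(\mu)$. Then $T>0$, so $-T\in\supp\nu$. The local inverse of $U$ extends $F$ analytically to a disc centered at $T$, with real values on the real axis. By Stieltjes inversion, $\nu$ vanishes near $-T$, a contradiction. So every $\lambda<\lmin(\mu)$ is a value of $F$ on $(T,\infty)$.
\end{proof}

Let $n\geq2$. By \eqref{eq:RGamma}, the measure $\mu^\Gamma$ is freely infinitely divisible with parameters $m$ and $\frac{n+1}{2n}D_{1/n}\nu+\frac{n-1}{2n}D_{-1/n}\nu$, where $D_r$ is the dilation by $r$. If $\supp\nu\subset[0,\infty)$, Lemma \ref{lem:edge} with $u=v/n$ gives
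\begin{equation}\label{eq:edgeGamma}
\lmin(\mu^\Gamma)=\sup_{v>\max\supp\nu}\Big[m-\frac vn-\int\Big(\frac{n+1}{2(v+t)}+\frac{n-1}{2(v-t)}\Big)d\nu(t)\Big].
\end{equation}

\begin{theorem}\label{thm:optimal}
Let $n\geq2$, let $\mu$ be freely infinitely divisible with parameters $(m,\nu)$, and let $\varphi:M_n\to M_k$ be admissible.
\begin{enumerate}
\item If $\supp\nu\subset[0,\infty)$, then $\lmin(\mu^\varphi)\geq\lmin(\mu^\Gamma)$.
\item If $\supp\nu\subset(-\infty,0]$, then $\lmin(\mu^\varphi)\geq\lmin(\mu)$.
\end{enumerate}
\end{theorem}
\begin{proof}
(1) Fix $v>\max\supp\nu$ and $t\in\supp\nu$. Then $v+tC\geq v-t>0$. On $[-1,\infty)$, the function $f(y)=y^2/(v+ty)$ satisfies
$$f''(y)=\frac{2v^2}{(v+ty)^3}>0,\qquad f'''(y)=-\frac{6v^2t}{(v+ty)^4}\leq0.$$
Let $g(y)=g_0+g_1y+g_2y^2$ be determined by $g(\pm1)=f(\pm1)$ and $g'(1)=f'(1)$. The coefficient $g_2$ is a second divided difference of $f$, so it is positive. By the remainder formula for Hermite interpolation, for each $y\geq-1$ there is $\zeta\geq-1$ with
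$$f(y)-g(y)=\tfrac16f'''(\zeta)(y+1)(y-1)^2\leq0.$$
Since $C\geq-I$, we get $0\leq f(C)\leq g(C)$. Taking partial traces and using admissibility,
$$\|\Tr_nf(C)\|\leq ng_0+g_1+ng_2=\frac{n+1}2g(1)+\frac{n-1}2g(-1)=\frac{n+1}{2(v+t)}+\frac{n-1}{2(v-t)}.$$
Insert this in Proposition \ref{prop:lehner}, take the supremum over $v$, and compare with \eqref{eq:edgeGamma}.

(2) Take $v=nu$ with $u>T=-\min\supp\nu$. For $t\in\supp\nu$ we have $v+tC\geq n(u+t)>0$, because $C\leq nI$. Hence $\|\Tr_n[C^2(v+tC)^{-1}]\|\leq1/(u+t)$. Proposition \ref{prop:lehner} gives $\lmin(\mu^\varphi)\geq F(u)$, and Lemma \ref{lem:edge} concludes.
\end{proof}

For the free Poisson law, \eqref{eq:edgeGamma} reads
\begin{equation}\label{eq:edgeMP}
\lmin(\pi_c^\Gamma)=\sup_{v>1}\frac vn\Big(c\,\frac{n(v-n)}{v^2-1}-1\Big).
\end{equation}
The maximum of $n(v-n)/(v^2-1)$ over $v>1$ is $1/c_n$, attained at $v=n+\sqrt{n^2-1}$. So $\lmin(\pi_c^\Gamma)$ is positive for $c>c_n$ and negative for $c<c_n$, which is the result of \cite{BN1}.

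\section{The separability threshold}\label{sec:threshold}

\begin{theorem}\label{thm:main}
Let $\rho=W/\Tr W$ be the random state on $\CC^2\otimes\CC^d$ induced by an environment of dimension $s$.
\begin{enumerate}
\item If $d\to\infty$ and $s/(2d)\to c\in(0,2+\sqrt3)$, then with probability tending to one $\rho$ is not PPT, and so is entangled.
\item For each $c>2+\sqrt3$ there is $\gamma>0$ such that, for all large $d$ and all $s\geq2cd$,
$$\PP(\rho\text{ is separable})\geq1-e^{-\gamma d}.$$
\end{enumerate}
\end{theorem}
\begin{proof}
Part (1) is contained in \cite{BN1}; it also follows from \eqref{eq:strong} and \eqref{eq:edgeMP}.

For (2), choose integers $p,q$ such that $c'=p/(2q)$ lies in $(2+\sqrt3,c)$. By Lemma \ref{lem:reduction}, applied to the separable cones, it is enough to treat $(d,s)=(qN,pN)$. Put $\lambda=\lmin(\pi_{c'}^\Gamma)>0$. Lemma \ref{lem:admissible} and Theorem \ref{thm:optimal} give $\lmin(\pi_{c'}^{\varphi_z})\geq\lambda$ for all $|z|=1$. By Proposition \ref{prop:uniform}, for each $z$ we have $W(z)\geq\lambda/2$, except with probability exponentially small in $d$. Take a union bound over a finite net of the circle with mesh $\lambda/(32c')$. On the event $\cG$,
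$$\|W(z)-W(z')\|\leq|z-z'|\,\|W\|\leq16c'|z-z'|.$$
So $W(z)\geq0$ on the whole circle, except with exponentially small probability. Theorem \ref{thm:criterion} then shows that $W$ is separable.
\end{proof}

The same argument computes the distance to the separable cone, along the identity, for a larger class of ensembles. For self-adjoint $X\in M_2\otimes M_d$, put
$$\lambda_{\mathrm{sep}}(X)=\sup\{\lambda\in\RR:X-\lambda I\text{ is separable}\}.$$

\begin{theorem}\label{thm:general}
Let $X_d\in M_2\otimes M_d$ be unitarily invariant and converge strongly to a freely infinitely divisible law $\mu$ with parameters $(m,\nu)$. Suppose that $\nu$ is supported in $[0,\infty)$ or in $(-\infty,0]$. Then, almost surely,
$$\lim_{d\to\infty}\lambda_{\mathrm{sep}}(X_d)=\min\{\lmin(\mu),\lmin(\mu^\Gamma)\}.$$
\end{theorem}
\begin{proof}
Separable matrices are PPT, and the maps $\varphi_z$ are unital. With Theorem \ref{thm:criterion}, this gives
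$$\min_{|z|=1}\lmin(X_d(z))\leq\lambda_{\mathrm{sep}}(X_d)\leq\min\{\lmin(X_d),\lmin(X_d^\Gamma)\}.$$
By \eqref{eq:strong}, the right side has the stated limit. The functions $z\mapsto\lmin(X_d(z))$ are $\|X_d\|$-Lipschitz, and $\|X_d\|$ is almost surely bounded. Applying \eqref{eq:strong} on a countable dense subset of the circle shows that the lower limit of the left side is at least $\inf_z\lmin(\mu^{\varphi_z})$. Theorem \ref{thm:optimal} finishes the proof.
\end{proof}

\section{Arbitrary positive maps}\label{sec:maps}

\subsection{Blocks of fixed size}

Theorem \ref{thm:optimal} shows that no single positive map has a threshold above $c_n$. We now let the map vary with $d$, and then with the state itself.

\begin{theorem}\label{thm:adaptive}
Fix $n\geq2$ and $c>c_n$. There is $\delta>0$ such that the following statements hold for all large $d$ and all $s\geq cnd$.
\begin{enumerate}
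\item For each positive map $\varphi:M_n\to M_k$ with $k\leq e^{\delta d}$, we have $\PP(W^\varphi\geq0)\geq1-e^{-\delta d}$.
\item With probability at least $1-e^{-\delta d}$, we have $W^\varphi\geq0$ simultaneously for all positive maps $\varphi:M_n\to M_k$ with $k\leq\delta d$. On this event, the compression of $W$ to $\CC^n\otimes E$ is separable for every subspace $E\subset\CC^d$ of dimension at most $\delta d$.
\end{enumerate}
\end{theorem}
\begin{proof}
We may restrict to unital maps. Both statements concern cones to which Lemma \ref{lem:reduction} applies. (For (1), take $\cK_d=\{X:X^\varphi\geq0\}$ if $k\leq e^{\delta d}$, and the whole space otherwise.) After decreasing $c$, we may thus assume that $c=p/(nq)>c_n$ and $(d,s)=(qN,pN)$. Put $\lambda=\lmin(\pi_c^\Gamma)>0$. By Theorem \ref{thm:optimal} and Proposition \ref{prop:uniform}, there is $\gamma>0$ such that, for large $d$,
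\begin{equation}\label{eq:single}
\PP\big(\lmin(W^\varphi)\leq\lambda/2\big)\leq e^{-\gamma d}
\end{equation}
for every unital positive $\varphi$ with $k\leq e^{\gamma d}$. This proves (1).

For (2), write a vector $\xi\in\CC^k\otimes\CC^d$ in Schmidt form, $\xi=\sum_a\sqrt{w_a}\,e_a\otimes f_a$, with $w_a>0$ and orthonormal families $(e_a)$ and $(f_a)$. Then
\begin{equation}\label{eq:schmidt}
\langle\xi,X^\varphi\xi\rangle=\sum_{i,j}\sum_{a,b}\sqrt{w_aw_b}\,\langle e_a,\varphi(E_{ij})e_b\rangle\langle f_a,X_{ij}f_b\rangle.
\end{equation}
Put $L=256cn^3/\lambda$. Call $\xi$ \emph{flat} if $w_a\leq e^L\|\xi\|^2/k$ for all $a$.

\smallskip
\emph{Step 1: flat vectors.} Let $k\leq d$. Let $\Phi_\varphi(G)$ be the minimum of $\langle\xi,W^\varphi\xi\rangle$ over flat unit vectors. For such vectors, \eqref{eq:schmidt} and the bound $\|C\|_2^2\leq nk$ give
$$|\langle\xi,X^\varphi\xi\rangle|\leq\frac{e^L}k\|C\|_2\|X\|_2\leq e^L\sqrt{n/k}\,\|X\|_2.$$
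For $G,G'\in\cG$ we have $\|W-W'\|_2\leq8\sqrt{c/(nd)}\,\|G-G'\|_2$. So $\Phi_\varphi$ is Lipschitz on $\cG$ with constant $8e^L\sqrt{c/(kd)}$. By \eqref{eq:single}, the event $\cG\cap\{\Phi_\varphi\geq\lambda/2\}$ has probability at least $1/2$ for large $d$, uniformly in $k$ and $\varphi$. Gaussian concentration yields
$$\PP\big(\cG\cap\{\Phi_\varphi\leq\lambda/4\}\big)\leq e^{-\gamma_1kd},\qquad\gamma_1=\frac{\lambda^2}{1024\,c\,e^{2L}}.$$

Put $\eta=\lambda/(128cn^2)$. The Choi matrices of unital positive maps lie in a ball of radius $n$ in a real normed space of dimension $n^2k^2$. This set therefore contains an $\eta$-net, for the operator norm, of cardinality at most $(1+2n/\eta)^{n^2k^2}=:e^{Mk^2}$. On $\cG$ we have $\|W\|\leq16c$. By \eqref{eq:crude}, moving $C_\varphi$ by $\eta$ then moves $W^\varphi$ by at most $\lambda/8$. Take $\delta\leq\min\{1,\gamma_1/(2M)\}$. Outside an event of probability at most $e^{-s}+\sum_{k\geq1}e^{-\gamma_1kd/2}$, the event $\cG$ holds and
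\begin{equation}\label{eq:flat}
\langle\xi,W^\varphi\xi\rangle\geq\frac\lambda8\|\xi\|^2
\end{equation}
for all $k\leq\delta d$, all unital positive $\varphi:M_n\to M_k$, and all flat $\xi\in\CC^k\otimes\CC^d$.

\smallskip
\emph{Step 2: general vectors.} We work on this good event, and slice the Schmidt coefficients, in the spirit of Connes' level set argument \cite{Co}. Let $k\leq\delta d$, let $\varphi$ be unital and positive, and let $\xi$ be any unit vector. For $t\in\RR$, put
$$J_t=\{a:t\leq\log w_a<t+L\},\qquad\xi_t=\sum_{a\in J_t}\sqrt{w_a}\,e_a\otimes f_a.$$
The vector $\xi_t$ is flat as an element of $\mathrm{span}\{e_a:a\in J_t\}\otimes\CC^d$. The compression of $\varphi$ to this span is unital and positive. So \eqref{eq:flat} applies to $\xi_t$, and
$$\frac1L\int_\RR\langle\xi_t,W^\varphi\xi_t\rangle\,dt\geq\frac\lambda{8L}\int_\RR\|\xi_t\|^2dt=\frac\lambda8.$$
The left side is the sum \eqref{eq:schmidt} for $X=W$, with the term $(a,b)$ multiplied by $(1-|\log(w_a/w_b)|/L)_+$. We have $\sqrt{w_aw_b}\,|\log(w_a/w_b)|\leq|w_a-w_b|\leq w_a+w_b$. So the left side differs from $\langle\xi,W^\varphi\xi\rangle$ by at most
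$$\frac1L\sum_{i,j}\sum_{a,b}(w_a+w_b)\,|\langle e_a,\varphi(E_{ij})e_b\rangle|\,|\langle f_a,W_{ij}f_b\rangle|\leq\frac2L\sum_{i,j}\|\varphi(E_{ij})\|\,\|W_{ij}\|\leq\frac{32cn^3}L=\frac\lambda8.$$
The first inequality is Cauchy--Schwarz, in $b$ for the terms with $w_a$ and in $a$ for the terms with $w_b$. Hence $\langle\xi,W^\varphi\xi\rangle\geq0$.

Finally, compression to $\CC^n\otimes E$ commutes with $\varphi\otimes\mathrm{id}$. The last assertion thus follows from the criterion of \cite{HHH} with $k=\dim E$.
\end{proof}

\begin{remark}
In general, the bound on $k$ in part (2) has the right order. By \cite[Theorem 1.1]{Ne}, $W$ is entangled when $2\sqrt c\,(1+\sqrt{n-1})<n-1$. For $n\geq25$ this allows $c>c_n$, and some positive map with $k=d$ then detects $W$. So $c_n$ is the separability threshold for $n=2$ and is not for $n\geq25$. We do not decide the intermediate cases.
\end{remark}

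\subsection{Blocks of growing size}

The next bound holds in all dimensions. For $n=d$ the constant $4$ cannot be lowered, because of the transposition \cite{Au}.

\begin{theorem}\label{thm:balanced}
For each $c>4$ there is $\gamma>0$ such that, for all $n,d,k$, all $s\geq cnd$ and all positive maps $\varphi:M_n\to M_k$,
$$\PP(W^\varphi\not\geq0)\leq kd\,e^{-\gamma\min(n,d)}.$$
\end{theorem}

We compare $W^\varphi$ with a Gaussian matrix by combining Lindeberg's method with Stahl's theorem, an idea due to Tropp \cite{Tr1,Tr2}. Here a \emph{standard} GUE matrix $S$ is one with $\EE(\Tr HS)^2=\|H\|_2^2$ for all self-adjoint $H$. We use three known results.
\begin{itemize}
\item[(a)] For self-adjoint matrices $A,Z$, there is a finite positive measure $\omega$ on $[\lmin(Z),\lambda_{\max}(Z)]$ such that $\Tr e^{A-tZ}=\int e^{-ty}d\omega(y)$ for all real $t$ \cite{St,Er}.
\item[(b)] Let $A_a$ be self-adjoint matrices, and fix a pairing of $\{1,\dots,2p\}$. The sum of $\Tr(A_{a_1}\cdots A_{a_{2p}})$ over the indices which agree on each pair has modulus at most $\Tr(\sum_aA_a^2)^p$ \cite{Bu}.
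\item[(c)] A standard $d\times d$ GUE matrix satisfies $\EE\Tr e^{tS}\leq d\exp(2t\sqrt d+t^2/2)$ for $t\geq0$ \cite[Section 3]{HT}.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{thm:balanced}]
Let $\varphi$ be unital. If $g_1,\dots,g_s$ are the columns of $G$, then $ndW^\varphi=sI+\sum_jZ_j$, where the $Z_j=(g_jg_j^*-I)^\varphi$ are independent and centered. Write one column as $g=\sum_ie_i\otimes Ye_i$, where $Y$ is a $d\times n$ Gaussian matrix. Then $(gg^*)^\varphi=(I\otimes Y)C(I\otimes Y)^*$. Since $C\geq-I$,
$$Z:=(gg^*-I)^\varphi\geq-\beta I,\qquad\beta=1+\|Y\|^2.$$
Put $\theta=\varepsilon/(n+d)$, and define $b\geq1$ by $b^2=1+3(\EE(e^{\theta\beta}-1)^2)^{1/2}$. By \eqref{eq:norm}, $\PP(\beta/(n+d)>9+r)\leq e^{-r}$ for $r\geq0$. So $b\to1$ as $\varepsilon\to0$, uniformly in $n$ and $d$.

Fix a self-adjoint matrix $A\in M_k\otimes M_d$. For self-adjoint $X\in M_n\otimes M_d$, let $Q(X)$ be the second derivative of $t\mapsto\Tr e^{A+tX^\varphi}$ at $0$. By (a), the quadratic form $Q$ is non-negative. So $Q(X)=\sum_r(\Tr H_rX)^2$ for some self-adjoint matrices $H_r$. For $y\geq-\beta$ we have $e^{-\theta y}\leq1-\theta y+\frac12\theta^2y^2e^{\theta\beta}$. Integrating against the measure in (a), and using $\EE Z=0$, gives
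$$\EE\Tr e^{A-\theta Z}\leq\Tr e^A+\frac{\theta^2}2\,\EE\big[e^{\theta\beta}Q(gg^*-I)\big].$$
The variable $\zeta_r=\Tr H_r(gg^*-I)$ is a weighted sum of independent centered exponential variables, with $\EE\zeta_r^2=\|H_r\|_2^2$ and $\EE\zeta_r^4\leq9\|H_r\|_2^4$. By Cauchy--Schwarz, $\EE[e^{\theta\beta}\zeta_r^2]\leq b^2\|H_r\|_2^2$. If $S$ is a standard GUE matrix in $M_n\otimes M_d$, we obtain
$$\EE\Tr e^{A-\theta Z}\leq\Tr e^A+\frac{\theta^2b^2}2\,\EE Q(S)\leq\EE\Tr e^{A+\theta bS^\varphi}.$$
The last step uses (a), the symmetry of $S$, and $\cosh y\geq1+y^2/2$. Since $A$ is arbitrary, we can replace the $Z_j$ one at a time:
$$\EE\Tr\exp\Big(-\theta\sum_jZ_j\Big)\leq\EE\Tr\exp\big(\theta b\sqrt s\,S^\varphi\big).$$

Now $S^\varphi=\sum_a\varphi(\sigma_a)\otimes S_a$, where the $S_a$ are independent standard $d\times d$ GUE matrices and $\sum_a\varphi(\sigma_a)^2\leq nI$. Odd moments vanish. In Wick's formula for $\EE\Tr(S^\varphi)^{2p}$, each pairing contributes its non-negative weight in $\EE\Tr S_1^{2p}$, multiplied by a sum which is at most $kn^p$ in modulus by (b). With (c), we get
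$$\EE\Tr e^{tS^\varphi}\leq k\,\EE\Tr e^{t\sqrt nS_1}\leq kd\exp\big(2t\sqrt{nd}+t^2n/2\big).$$
If $W^\varphi\not\geq0$, then $\sum_jZ_j$ has an eigenvalue below $-s$. By Markov's inequality,
$$\PP(W^\varphi\not\geq0)\leq kd\exp\Big[-\theta s\Big(1-\frac{2b}{\sqrt c}-\frac{\varepsilon b^2}2\Big)\Big].$$
Choose $\varepsilon=\varepsilon(c)$ so small that the inner bracket is at least $\frac12(1-2/\sqrt c)$. It remains to note that $\theta s\geq2\varepsilon\min(n,d)$.
\end{proof}

\section{Examples: specific distributions}\label{sec:examples}

\subsection{GUE matrices}

For a semicircle law, \eqref{eq:RGamma} gives $\mu^\Gamma=\mu$. By Theorem \ref{thm:general}, a shifted GUE matrix therefore becomes separable as soon as it becomes positive.

\begin{corollary}
Let $X_d\in M_2\otimes M_d$ be GUE matrices converging to the semicircle law on $[-2,2]$. For every $\alpha\in(0,1)$, almost surely, $2I+\alpha X_d$ is separable for all large $d$.
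\end{corollary}

This range is optimal. The range given in \cite{Ne} is $\alpha<1/\sqrt5$.

\subsection{Compound Wishart matrices and white noise}

The compound free Poisson law whose free cumulants are the moments of a measure $\eta$ has $d\nu=t^2d\eta$. So Theorem \ref{thm:general} covers all compound Wishart matrices with weights of one sign, provided that they converge strongly. For the usual Wishart matrices, it gives the exact amount of noise needed to remove the entanglement.

\begin{corollary}
Let $\rho$ be as in Theorem \ref{thm:main}, with $s/(2d)\to c\in(0,2+\sqrt3)$. Let $\lambda=-\lmin(\pi_c^\Gamma)>0$ be given by \eqref{eq:edgeMP} with $n=2$. The least $\varepsilon$ for which $(1-\varepsilon)\rho+\varepsilon I/(2d)$ is separable converges almost surely to $\lambda/(c+\lambda)$.
\end{corollary}
\begin{proof}
The mixture is proportional to $W+\frac\varepsilon{1-\varepsilon}\frac{\Tr W}{2d}I$. We have $\Tr W/(2d)\to c$, and $\lambda_{\mathrm{sep}}(W)\to-\lambda$ by Theorem \ref{thm:general}.
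\end{proof}

\subsection{Random pure states of many qubits}

Since $2<2+\sqrt3<4$, Theorem \ref{thm:main} locates the following transition to the exact qubit.

\begin{corollary}
Consider a uniformly random pure state of $N$ qubits, one given qubit, and a given set of $r$ other qubits. With probability tending to one as $N\to\infty$, the qubit is entangled with this set if $r\geq\lfloor N/2\rfloor-1$, and is not if $r\leq\lfloor N/2\rfloor-2$.
\end{corollary}
\begin{proof}
The reduced state is an induced state with $d=2^r$ and $s/(2d)=2^{N-2r-2}$. This ratio is $4$ or $8$ for $r=\lfloor N/2\rfloor-2$, and it is $1$ or $2$ for $r=\lfloor N/2\rfloor-1$. Theorem \ref{thm:main} settles these two cases. The others follow, because tracing out qubits preserves separability.
\end{proof}

\begin{thebibliography}{KCKL00}

\bibitem[And73]{An} T. Ando, \emph{Structure of operators with numerical radius one}, Acta Sci. Math. (Szeged) \textbf{34} (1973), 11--15.

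\bibitem[ANV16]{ANV} O. Arizmendi, I. Nechita, and C. Vargas, \emph{On the asymptotic distribution of block-modified random matrices}, J. Math. Phys. \textbf{57} (2016), 015216.

\bibitem[AS17]{AS} G. Aubrun and S. Szarek, \emph{Dvoretzky's theorem and the complexity of entanglement detection}, Discrete Analysis (2017), arXiv:1510.00578.

\bibitem[ASY14]{ASY} G. Aubrun, S. Szarek, and D. Ye, \emph{Entanglement thresholds for random induced states}, Comm. Pure Appl. Math. \textbf{67} (2014), 129--171.

\bibitem[Aub12]{Au} G. Aubrun, \emph{Partial transposition of random states and non-centered semicircular distributions}, Random Matrices Theory Appl. \textbf{1} (2012), 1250001.

\bibitem[BN13]{BN1} T. Banica and I. Nechita, \emph{Asymptotic eigenvalue distributions of block-transposed Wishart matrices}, J. Theoret. Probab. \textbf{26} (2013), 855--869.

\bibitem[BN15]{BN2} T. Banica and I. Nechita, \emph{Block-modified Wishart matrices and free Poisson laws}, Houston J. Math. \textbf{41} (2015), 113--134.

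\bibitem[Buc01]{Bu} A. Buchholz, \emph{Operator Khintchine inequality in non-commutative probability}, Math. Ann. \textbf{319} (2001), 1--16.

\bibitem[CGvH24]{CGV} C.-F. Chen, J. Garza-Vargas, and R. van Handel, \emph{A new approach to strong convergence II. The classical ensembles}, arXiv:2412.00593.

\bibitem[CHN17]{CHN} B. Collins, P. Hayden, and I. Nechita, \emph{Random and free positive maps with applications to entanglement detection}, Int. Math. Res. Not. (2017), arXiv:1505.08042.

\bibitem[CM14]{CM} B. Collins and C. Male, \emph{The strong asymptotic freeness of Haar and deterministic matrices}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{47} (2014), 147--163.

\bibitem[CNY12]{CNY} B. Collins, I. Nechita, and D. Ye, \emph{The absolute positive partial transpose property for random induced states}, Random Matrices Theory Appl. \textbf{1} (2012), 1250002.

\bibitem[Con76]{Co} A. Connes, \emph{Classification of injective factors}, Ann. of Math. \textbf{104} (1976), 73--115.

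\bibitem[Ere15]{Er} A. Eremenko, \emph{Herbert Stahl's proof of the BMV conjecture}, Sb. Math. \textbf{206} (2015), 87--92.

\bibitem[HHH96]{HHH} M. Horodecki, P. Horodecki, and R. Horodecki, \emph{Separability of mixed states: necessary and sufficient conditions}, Phys. Lett. A \textbf{223} (1996), 1--8.

\bibitem[Hor97]{Ho} P. Horodecki, \emph{Separability criterion and inseparable mixed states with positive partial transposition}, Phys. Lett. A \textbf{232} (1997), 333--339.

\bibitem[HT03]{HT} U. Haagerup and S. Thorbj{\o}rnsen, \emph{Random matrices with complex Gaussian entries}, Expo. Math. \textbf{21} (2003), 293--337.

\bibitem[JLN14]{JLN} M. A. Jivulescu, N. Lupa, and I. Nechita, \emph{On the reduction criterion for random quantum states}, J. Math. Phys. \textbf{55} (2014), 112203.

\bibitem[Joh13]{Jo} N. Johnston, \emph{Separability from spectrum for qubit-qudit states}, Phys. Rev. A \textbf{88} (2013), 062330.

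\bibitem[KCKL00]{KCKL} B. Kraus, J. I. Cirac, S. Karnas, and M. Lewenstein, \emph{Separability in $2\times N$ composite quantum systems}, Phys. Rev. A \textbf{61} (2000), 062302.

\bibitem[Leh99]{Le} F. Lehner, \emph{Computing norms of free operators with matrix coefficients}, Amer. J. Math. \textbf{121} (1999), 453--486.

\bibitem[LLCM22]{LLCM} P. Liu, Z. Liu, S. Chen, and X. Ma, \emph{Fundamental limitation on the detectability of entanglement}, Phys. Rev. Lett. \textbf{129} (2022), 230503.

\bibitem[MS26]{MS} A. Montanari and B. Saeed, \emph{Variational formulas for the spectrum of block Wishart matrices}, arXiv:2606.27774.

\bibitem[Nec18]{Ne} I. Nechita, \emph{On the separability of unitarily invariant random quantum states -- the unbalanced regime}, Adv. Math. Phys. (2018), arXiv:1802.00067.

\bibitem[NS06]{NS} A. Nica and R. Speicher, \emph{Lectures on the combinatorics of free probability}, Cambridge University Press, 2006.

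\bibitem[PvH25]{PvH} E. Parmaksiz and R. van Handel, \emph{Computing extreme singular values of free operators}, arXiv:2510.23987.

\bibitem[Sta13]{St} H. Stahl, \emph{Proof of the BMV conjecture}, Acta Math. \textbf{211} (2013), 255--290.

\bibitem[Tro25]{Tr1} J. A. Tropp, \emph{Comparison theorems for the minimum eigenvalue of a random positive-semidefinite matrix}, arXiv:2501.16578.

\bibitem[Tro26]{Tr2} J. A. Tropp, \emph{Comparison theorems for the extreme eigenvalues of a random symmetric matrix}, arXiv:2603.04365.

\end{thebibliography}

\end{document}
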